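# An Approximation Scheme for Non-Gaussian Nonlinear Compressed Sensing via Stein Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** One-bit measurements with independent subgaussian entries, Bernoulli entries included, can be decoded in polynomial time almost as well as by exhaustive search. For each fixed $\gamma>0$ we construct an estimator with prediction error at most $(1+\gamma)\eta+\epsilon$, where $\eta$ is the error of the best sparse threshold model of a given bit precision and the noise is arbitrary. The number of measurements is polynomial in the sparsity, the precision and $1/\epsilon$, and logarithmic in the dimension. On the Boolean cube this is a polynomial time approximation scheme for agnostic learning of halfspaces, where the best earlier polynomial time guarantee was $O(\eta^{1/25})+\epsilon$. The proof uses a matrix valued Stein discrepancy. It shows that a subgaussian product measure, conditioned on any event of probability $e^{-L}$, has nearly normal projections in all spread directions orthogonal to a computable subspace of dimension $O(L)$.

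*Keywords:* one-bit sensing, single-index model, agnostic learning, Stein's method, localization.

*Math Subject Classification:* 60F05, 68Q32, 94A12

## 1. Introduction

Suppose we observe $m$ independent copies of a pair $(y,\mathbf a)\in\{-1,1\}\times\mathbb R^d$, where the sensing vector $\mathbf a$ has independent entries satisfying

$$
Ea_j=0,\qquad Ea_j^2=1,\qquad \|a_j\|_{\psi_2}:=\sup_{p\ge1}p^{-1/2}(E|a_j|^p)^{1/p}\le\kappa. \tag{1.1}
$$

Nonlinear compressed sensing explains $y$ through a sparse unit vector $\mathbf x$ and an unknown function $\theta$, by

$$
E[y\mid\mathbf a]=\theta(\langle\mathbf a,\mathbf x\rangle). \tag{1.2}
$$

The basic case is $y=\operatorname{sign}\langle\mathbf a,\mathbf x\rangle$, with $\operatorname{sign}(0)=1$.

For Gaussian sensing, Plan and Vershynin [19] recover $\mathbf x$ from the average of the vectors $y_i\mathbf a_i$. Ai, Lapanowski, Plan and Vershynin [1] extend this to subgaussian sensing, at the cost of an error $\alpha$ that does not decrease with $m$. Goldstein and Wei [15] bound $\alpha$ by Stein discrepancies of the sensing law. For the sign function their bound is proportional to the square root of $\|\mathbf x\|_\infty$ times the Wasserstein distance from that law to its zero bias transform. These results are informative when the sensing is nearly Gaussian or the signal is spread out.

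Two effects contribute to this error. First, discrete sensing may not identify $\mathbf x$: under symmetric Bernoulli sensing, the directions $(1,\frac12)$ and $(1,-\frac12)$ produce the same bits [1]. This effect disappears if an estimator is judged by its predictions. The second effect is a defect of the estimator. For $\mathbf x$ proportional to $(3,1,1,1,1)$ and noiseless Bernoulli measurements, $E[y\mathbf a]=(7,1,1,1,1)/8$, and this vector predicts one bit in sixteen incorrectly.

We therefore ask how much accuracy an efficient and robust decoder must lose because the sensing is not Gaussian. Let $\eta$ be the error of the best halfspace, with nothing assumed about the noise.

- Under isotropic log-concave sensing, error $O(\eta)+\epsilon$ is attainable in polynomial time [3], also with few measurements for sparse signals [2]. See [23] for affine halfspaces.
- For homogeneous halfspaces under rotation invariant sensing, the factor can be lowered to $1+\gamma$. This is due to Daniely [10] on the sphere; see [12] for the Gaussian.
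- Under product laws, polynomial regression reaches $\eta+\epsilon$, but takes time $d^{\operatorname{poly}(1/\epsilon)}$ [18, 5].
- Under Bernoulli sensing, the first fully polynomial time robust algorithm is due to Chandrasekaran, Klivans, Stavropoulos and Vasilyan [8]. Its error is $O(\eta^{1/25})+\epsilon$.

Dithering [13] avoids the difficulty by changing the measurements. Without it, as far as we know, no constant multiple of $\eta$ had been attained in polynomial time for Bernoulli sensing. We show that every factor $1+\gamma$ is attainable, for every law satisfying (1.1).

Vectors are printed in bold. We put $\mathbf z=(1,\mathbf a)$, with coordinates numbered $0,\ldots,d$, and identify $\mathbb R^d$ with $\mathbf e_0^\perp$. Statements about support and sparsity ignore coordinate $0$. We write $[t]_A=\max(-A,\min(t,A))$, and $\Pi_V$ for the orthogonal projection onto $V$.

### 1.1 Estimator and main result

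The estimator is compared with the following class.

**Definition 1.1 (Threshold model).** A threshold model of order $k$ consists of a function $G:\{-1,1\}^k\to\{-1,1\}$ and $s$-sparse vectors $\mathbf w_1,\ldots,\mathbf w_k\in\mathbb R^{d+1}$. It predicts

$$
f(\mathbf a)=G\big(\operatorname{sign}\langle\mathbf w_1,\mathbf z\rangle,\ldots,\operatorname{sign}\langle\mathbf w_k,\mathbf z\rangle\big).
$$

We let $\eta$ be the infimum of $P[y\ne f(\mathbf a)]$ over these models.

Under (1.2) the Bayes rule is such a model whenever $\{\theta\ge0\}$ is a union of at most $k/2$ intervals. This includes even functions $\theta$, for which $E[y\mathbf a]$ may vanish.

**Definition 1.2 (Precision and score).** A model has precision $b$ if $\|\mathbf w_l\|_2\le2^b$ for all $l$. Its score $S$ equals $1$ when $y=f(\mathbf a)$ and $|\langle\mathbf w_l,\mathbf z\rangle|\ge1$ for all $l$, and equals $-1$ otherwise. We let $\eta_b$ be the infimum of $P[S=-1]$ over models of precision $b$.

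The parameter $b$ plays the role of bit length in linear programming, and $\eta_b$ decreases to $\eta$ as $b\to\infty$.

**Theorem 1.3.** *For all $\kappa$, $k$ and $\gamma\in(0,1)$ there are a constant $C$ and a randomized algorithm with the following property. Let $(y,\mathbf a)$ have any law on $\{-1,1\}\times\mathbb R^d$ under which the entries of $\mathbf a$ are independent and satisfy (1.1). Given $1\le s\le d$, $b\ge1$ and $\epsilon\in(0,1/2)$, the algorithm uses*

$$
m\le(sb/\epsilon)^C\log(2d)
$$

*observations and $(db/\epsilon)^C$ operations, and with probability at least $1-\epsilon$ returns a rule $\widehat f$, computable in polynomial time, such that*

$$
P[y\ne\widehat f(\mathbf a)]\le(1+\gamma)\eta_b+\epsilon .
$$

Operations are on real numbers, and eigendecompositions count as polynomial time steps. The algorithm needs no information on the sensing law beyond $\kappa$. In the standard cases the precision can be removed from the statement.

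**Corollary 1.4.** *Suppose in addition that the entries of $\mathbf a$ are symmetric Bernoulli, or that they have densities bounded by a constant, on which $C$ may then depend. Then $(s/\epsilon)^C\log(2d)$ observations and $(d/\epsilon)^C$ operations suffice for each of the following, with probability at least $1-\epsilon$.*

*(a) One obtains $\widehat f$ with $P[y\ne\widehat f(\mathbf a)]\le(1+\gamma)\eta+\epsilon$.*

*(b) If instead $y$ takes values in $[0,1]$, one obtains $\widehat f$ with*

$$
E|y-\widehat f(\mathbf a)|\le(1+\gamma)\inf_{\theta,\mathbf x}E|y-\theta(\langle\mathbf a,\mathbf x\rangle)|+\epsilon,
$$

*where $\mathbf x$ is $s$-sparse and $\theta:\mathbb R\to[0,1]$ has at most $k$ monotone pieces.*

In particular, if bits generated by a threshold model $f$ are corrupted with total probability $\eta_0$, then $P[\widehat f\ne f]\le(2+\gamma)\eta_0+\epsilon$. Neither $\|\mathbf x\|_\infty$ nor the distance to normality appears.

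**Remark 1.5.** One should not expect to take $\gamma=0$. For a single halfspace on the cube, that would give a subexponential algorithm for learning parities with noise [18].

The result has three limitations. The exponent $C$ is large, and we do not track it. The output is a prediction rule and not a vector. Finally, the pairs are i.i.d. and only $y$ is corrupted. The algorithm of [8] returns a halfspace and also tolerates corrupted sensing vectors. We do not know whether the factor $1+\gamma$ is compatible with these two features.

**Remark 1.6.** The estimator repeatedly concentrates on the observations that it does not yet explain. These may have probability as small as $\epsilon$, and their conditional law can be far from a product. We show that the damage is confined to $O(\log(1/\epsilon))$ directions, which can be found from the data. Exhaustive search over these directions costs only a power of $1/\epsilon$. Apart from a few large coordinates, the rest of the signal then acts as independent Gaussian noise.

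Section 2 proves the normal approximation, and Section 3 deduces Theorem 1.3. Appendix A states two quoted results. Appendix B contains the estimation details and the proof of Corollary 1.4.

## 2. Conditional discrepancy bounds via Stein's method

From now on, constants $C,c>0$ may change between occurrences. They depend only on $\kappa$, $k$ and the accuracy parameters $\gamma,R,\delta,\varrho$ in use.

**Definition 2.1 (Window).** A window on $J\subseteq\{1,\ldots,d\}$ is a function $\omega(y,\mathbf a)\in[0,1]$ that depends on $\mathbf a$ only through $\mathbf a_J$. For $L\ge3$, it has depth at most $L$ if $E\omega\ge e^{-L}$. Its law $\nu$ is given by $E_\nu[W]=E[\omega W]/E\omega$.

Auxiliary independent randomness has the same law under $P$ and $\nu$. Since $\nu\le e^LP$, Jensen's inequality gives

$$
E_\nu W\le L+\log Ee^W. \tag{2.1}
$$

Put $N=(|J|+1)sbe^L$. An object can be computed *efficiently* if, for every $p\in(0,1)$, it can be found with probability at least $1-p$ from $(N/p)^C\log(2d)$ fresh observations, using $(Nd/p)^C$ operations and evaluations of $\omega$. A procedure is aborted if it exceeds its stated bounds on resources or output size. It can therefore be run safely on inputs that violate its hypotheses.

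We use two operations on estimated quantities.

- To *test* a number $q$ at level $\lambda$ is to certify either $q\ge\lambda$ or $q\le2\lambda$.
- To *cut* a positive semidefinite matrix $M$ at level $\lambda$ is to find a subspace $V$ with $\mathbf u^TM\mathbf u\ge\lambda\|\mathbf u\|_2^2$ on $V$ and $\mathbf u^TM\mathbf u\le2\lambda\|\mathbf u\|_2^2$ on $V^\perp$. Necessarily $\dim V\le\operatorname{tr}M/\lambda$.

Appendix B checks that all our tests and cuts are efficient.

**Theorem 2.2.** *For every $R\ge1$ there are $C,\tau>0$, depending only on $R$ and $\kappa$, such that the following holds. Given $s\ge1$ and a window on $J$ of depth at most $L$, one can efficiently compute $J'\supseteq J$ and a subspace $V\subseteq\mathbb R^{J'}$ with*

$$
|J'\setminus J|\le(se^L)^C,\qquad \dim V\le CL,
$$

*such that*

$$
\Big|E_\nu e^{i\langle\mathbf u,\mathbf a\rangle}-e^{-\|\mathbf u\|_2^2/2}\Big|\le\frac1R
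$$

*for every $\mathbf u\in\mathbb R^d$ with $\mathbf u\perp V$, $\|\mathbf u\|_2\le R$, $\|\mathbf u\|_\infty\le\tau$, and at most $s$ nonzero coordinates outside $J'$.*

**Remark 2.3.** The order $L$ cannot be improved, as one sees by conditioning on the values of about $L$ Bernoulli coordinates. For means alone, a bound of this type is Chang's lemma [9], whose entropic proof [16] is the model for our use of (2.1). Stein's identity [21] was used to locate non-Gaussian directions in [6].

We apply the theorem in the following form.

**Corollary 2.4.** *For every $\delta>0$ there are $C$ and $\tau\in(0,1)$, depending only on $\delta,k,\kappa$, for which $J'$ and $V$ as above can be computed with the following property. Let $\mathbf u_1,\ldots,\mathbf u_k\perp V$ satisfy $\|\mathbf u_l\|_2\le1$ and $\|\mathbf u_l\|_\infty\le\tau$, and together use at most $s$ coordinates outside $J'$. Take any centered Gaussian law on $\mathbb R^k$ whose covariance is entrywise within $\tau$ of their Gram matrix. Then on an extension of $\nu$ there is $\mathbf g$ with this law and*

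$$
\nu\Big[\max_l|\langle\mathbf u_l,\mathbf a\rangle-g_l|>\delta\Big]\le\delta .
$$

*Proof.* Apply Theorem 2.2 to $\sum t_l\mathbf u_l$ for $\|\mathbf t\|_1\le R$, replacing its constant $\tau$ by $\min(\tau,1)/R$. The Gram matrices range over a compact set. By Lévy's continuity theorem, the Prokhorov distance between the two laws therefore tends to zero uniformly as $R\to\infty$. Strassen's theorem gives the coupling. ∎

### 2.1 The Stein matrix

For the rest of Section 2, fix $R$ and a small $\delta\in(0,1/10)$. Put

$$
A=6\kappa^2/\delta,\qquad \bar a_j=[a_j]_A-E[a_j]_A,\qquad \bar{\mathbf a}=(\bar a_j)_{j\in J}.
$$

Then $A\ge1$ and $|\bar a_j|\le2A$. Since $Ea_j^4\le16\kappa^4$,

$$
\operatorname{Var}(a_j-\bar a_j)\le\delta^2/2,\qquad 1-3\delta\le E\bar a_j^2\le1. \tag{2.2}
$$

Let $I$ be a uniformly random subset of $J$, independent of $(y,\mathbf a)$. Split $\bar{\mathbf a}=\mathbf X+\mathbf Y$, where $\mathbf X$ keeps the coordinates in $I$ and $\mathbf Y$ keeps the others.

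Let $\mathbf u$ be a unit vector, $q\ge1$ and $\mathbf Z\in\{\mathbf X,\mathbf Y,\bar{\mathbf a}\}$. Hoeffding's inequality gives the first of the bounds

$$
\|\langle\mathbf u,\mathbf Z\rangle\|_{L^q(P)}\le C_0A\sqrt q,\qquad
\|\langle\mathbf u,\mathbf Z\rangle\|_{L^q(\nu)}\le eC_0A\sqrt{q+L}, \tag{2.3}
$$

with an absolute constant $C_0\ge6$. The second follows from the first at exponent $q+L$.

Under $P$, the vector $\mathbf Y$ is uncorrelated with every function of $\mathbf X$. Our discrepancy records the failure of this property under $\nu$. For a polynomial feature map $\Phi:\mathbb R^J\to\mathbb R^n$, define the *Stein matrix*

$$
M(\Phi)=B\Gamma^{-1}B^T,\quad\text{where}\quad B=E_\nu[\mathbf Y\Phi(\mathbf X)^T],\quad \Gamma=\mathrm{Id}+E_\nu[\Phi(\mathbf X)\Phi(\mathbf X)^T].
$$

Its trace is bounded regardless of the number of features.

**Lemma 2.5.** *We have $\operatorname{tr}M(\Phi)\le2A^2L$. Moreover, for $\mathbf u\in\mathbb R^J$, $\mathbf c\in\mathbb C^n$ and $p=\mathbf c^T\Phi$,*

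$$
\big|E_\nu[\langle\mathbf u,\mathbf Y\rangle p(\mathbf X)]\big|^2\le\mathbf u^TM(\Phi)\mathbf u\,\big(\|\mathbf c\|_2^2+E_\nu|p(\mathbf X)|^2\big). \tag{2.4}
$$

*Proof.* Inequality (2.4) is the Cauchy–Schwarz inequality for $\mathbf u^TB\mathbf c$ with respect to $\Gamma$.

Write $M=M(\Phi)$ and $\mathbf F=B\Gamma^{-1}\Phi(\mathbf X)$. Then $E_\nu\langle\mathbf Y,\mathbf F\rangle=\operatorname{tr}M$ and $E_\nu\|\mathbf F\|_2^2\le\operatorname{tr}M$. Under $P$, given $I$ and $\mathbf X$, the coordinates of $\mathbf Y$ are independent, centered, and confined to intervals of length $2A$. By Hoeffding's lemma,

$$
E\exp\Big(A^{-2}\big(\langle\mathbf Y,\mathbf F\rangle-\tfrac12\|\mathbf F\|_2^2\big)\Big)\le1 .
$$

Now (2.1) gives $\operatorname{tr}M/(2A^2)\le L$. ∎

### 2.2 Polynomial features

We need features that approximate exponentials. Under $\nu$ a linear form can have size $\sqrt L$, and there are too many monomials of degree $\sqrt L$. A first use of the Stein matrix shows that high degree is needed only on a small subspace.

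**Lemma 2.6.** *One can efficiently compute a polynomial feature map $\Phi$ with at most $N^C$ components, one of them equal to $1$, with the following property. For every $\mathbf u\in\mathbb R^J$ with $\|\mathbf u\|_2\le2R$ there is $p_{\mathbf u}=\mathbf c^T\Phi$ with $\|\mathbf c\|_2\le e^{4R}$ and*

$$
\|e^{i\langle\mathbf u,\mathbf Z\rangle}-p_{\mathbf u}(\mathbf Z)\|_{L^2}\le\delta
$$

*for $\mathbf Z\in\{\mathbf X,\bar{\mathbf a}\}$, under both $P$ and $\nu$.*

*Proof.* Choose an integer $\ell$ with $(4RC_0A\sqrt\ell)^\ell/\ell!\le\delta/3$, and put $q=4\ell$. Let $\Phi_1(\mathbf t)=\mathbf t^{\otimes(q-1)}$. Cut $M(\Phi_1)$ at level $cL^{-q}$ to obtain $H\subseteq\mathbb R^J$. By Lemma 2.5, $\dim H\le CL^{q+1}$. If $c$ is small enough, (2.3) and (2.4) give

$$
\big|E_\nu[\langle\mathbf v,\mathbf Y\rangle\langle\mathbf v,\mathbf X\rangle^{q-1}]\big|\le1\qquad\text{for all unit }\mathbf v\perp H .
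$$

Given $(y,\mathbf a)$, the variable $\langle\mathbf v,\mathbf X-\mathbf Y\rangle$ is a Rademacher sum. By Khintchine's inequality its $L^q(\nu)$ norm is at most $2A\sqrt q$. Let $\mu=\|\langle\mathbf v,\mathbf X\rangle\|_{L^q(\nu)}$. Writing $\mathbf X=\mathbf Y+(\mathbf X-\mathbf Y)$ in one factor and using Hölder's inequality, we get

$$
\mu^q\le1+2A\sqrt q\,\mu^{q-1},\qquad\text{so}\qquad\mu\le3A\sqrt q .
$$

Since $\bar{\mathbf a}$ is the average of $2\mathbf X$ over $I$, Jensen's inequality and (2.3) now show that

$$
\|\langle\mathbf v,\mathbf Z\rangle\|_{L^q}\le C_0A\sqrt q\qquad\text{for all unit }\mathbf v\perp H, \tag{2.5}
$$

for both choices of $\mathbf Z$ and both measures.

Let $\mathcal T_n(t)=\sum_{j<n}(it)^j/j!$, so that $|e^{it}-\mathcal T_n(t)|\le|t|^n/n!$. Write $\mathbf u=\mathbf u'+\mathbf u''$ with $\mathbf u'\in H$ and $\mathbf u''\perp H$, and set

$$
p_{\mathbf u}(\mathbf t)=\mathcal T_D(\langle\mathbf u',\mathbf t\rangle)\,\mathcal T_\ell(\langle\mathbf u'',\mathbf t\rangle),\qquad D=\lceil C\sqrt L\rceil .
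$$

By (2.5), the second factor has error at most $\delta/3$ in $L^4$. By (2.3), the first has $L^4$ error at most

$$
\big(2e^2RC_0A\sqrt{4D+L}\,/D\big)^D,
$$

which is at most $\delta/3$ when the constant in $D$ is large. The product therefore has $L^2$ error at most $2\delta/3+\delta^2/9\le\delta$.

Let $\Phi(\mathbf t)$ list the entries of $(\Pi_H\mathbf t)^{\otimes j}\otimes\mathbf t^{\otimes j'}$ for $j<D$ and $j'<\ell$, with $\Pi_H\mathbf t$ written in an orthonormal basis of $H$. There are at most $(1+\dim H)^D(1+|J|)^\ell\le N^C$ entries. The coefficient vector of $p_{\mathbf u}$ has norm at most $e^{\|\mathbf u'\|_2+\|\mathbf u''\|_2}\le e^{4R}$. ∎

### 2.3 Proof of Theorem 2.2

In this proof the constants in $O(\cdot)$ depend only on $R$ and $\kappa$, and not on $\delta$. We take $\tau=\delta/A^2$ and prove the bound $O(\delta)$, which suffices.

**Step 1: the set $J'$.** By (1.1) we can fix an integer $n$ such that

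$$
\big(1+E\langle\mathbf v,\mathbf a\rangle^{2n}\big)^{1/2}/n!\le\delta\qquad\text{whenever }\|\mathbf v\|_2\le R. \tag{2.6}
$$

Compute $\Phi$ from Lemma 2.6, and let $\Gamma_0=\mathrm{Id}+E[\Phi(\bar{\mathbf a})\Phi(\bar{\mathbf a})^T]$. For each monomial $\psi$ of degree at most $2n$ in the entries $a_j$, $j\notin J$, test

$$
\Delta_\psi=\big\|\Gamma_0^{-1/2}E[\omega(\psi-E\psi)\Phi(\bar{\mathbf a})]\big\|_2
\quad\text{at level}\quad
\zeta=\tfrac16\delta e^{-L-4R}(R\sqrt s)^{-2n}.
$$

If a test certifies $\Delta_\psi\ge\zeta$, add the variables of that monomial to $J$ and start again.

In that event there is $p(\mathbf a_J)$ with $Ep^2\le1$ and $E[\omega p(\psi-E\psi)]\ge\zeta$. The function $p(\psi-E\psi)$ has norm at most $C$ in $L^2(P)$ and is orthogonal to all functions of $\mathbf a_J$. The enlargement therefore increases $\|E[\omega\mid\mathbf a_J]\|_{L^2(P)}^2$ by at least $c\zeta^2$. This quantity never exceeds $1$, so at most $(se^L)^C$ coordinates are added in total.

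The final set is $J'$, and we rename it $J$. All $\Delta_\psi$ are now at most $2\zeta$.

**Step 2: the subspace $V$.** Let $V$ be the sum of the following subspaces of $\mathbb R^J$:

1. the cut of $M(\Phi)$ at level $\delta^2$;
2. the cut of $E_\nu[\mathbf Y\mathbf Y^T]$ at level $1$;
3. the cut of $E_\nu[(\mathbf a_J-\bar{\mathbf a})(\mathbf a_J-\bar{\mathbf a})^T]$ at level $\delta^2$;
4. the span of the coordinates in a maximal family of disjoint pairs $\{j,j'\}$ for which a test certifies $|E_\nu[\chi_j\chi_{j'}]|\ge\delta^2$, where $\chi_j=\bar a_j^2-E\bar a_j^2$.

The first has dimension at most $CL$ by Lemma 2.5.

In the second and third, we cut $E_\nu[\mathbf Z\mathbf Z^T]$ at a level $\lambda$, where under $P$ the vector $\mathbf Z$ has independent, centered, subgaussian entries of variance at most $\lambda/2$. If the cut has dimension $r$, then (2.1) and Lemma A.1 give $t\lambda r/2\le L+Ct^2r$ for $0<t\le c$. Taking $t$ small gives $r\le CL$.

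If the fourth family has $r$ pairs, apply (2.1) and Hoeffding's lemma to $t\sum\pm\chi_j\chi_{j'}$. This gives $t\delta^2r\le L+Ct^2r$, and again $r\le CL$.

**Step 3: Stein's equation.** Let $\mathbf u$ be as in the theorem. Put

$$
\mathbf v=\mathbf u_J,\qquad \sigma=\|\mathbf v\|_2,\qquad \xi_j=v_j\bar a_j,\qquad U=\sum_j\xi_j .
$$

Then $\mathbf v\perp V$ and $|\xi_j|\le2\delta$. By the second subspace, $\langle\mathbf v,\mathbf Y\rangle$ is $O(1)$ in $L^2(\nu)$. Averaging over $I$ shows the same for $U$. By the fourth subspace and (2.2),

$$
\Big\|\sum_j\xi_j^2-\sigma^2\Big\|_{L^2(\nu)}\le3\delta R^2+\big(2\delta^2R^4+16A^4\tau^2R^2\big)^{1/2}=O(\delta). \tag{2.7}
$$

Let $t\in[0,1]$. Approximating the exponential by $p_{2t\mathbf v}$, and using (2.4) with the first subspace, gives

$$
E_\nu\big[\langle\mathbf v,\mathbf Y\rangle e^{2it\langle\mathbf v,\mathbf X\rangle}\big]=O(\delta). \tag{2.8}
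$$

The average over $I$ can be computed exactly:

$$
2E_I\big[\langle\mathbf v,\mathbf Y\rangle e^{2it\langle\mathbf v,\mathbf X\rangle}\big]
=\sum_j\xi_j\prod_{j'\ne j}\frac{1+e^{2it\xi_{j'}}}2
=e^{itU}\Big(U-i\sum_j\xi_j\tan(t\xi_j)\Big)\prod_j\cos(t\xi_j).
$$

By (2.7) and $|\xi_j|\le2\delta$, the product of cosines is within $O(\delta)$ of $e^{-t^2\sigma^2/2}$ in $L^2(\nu)$. Likewise $\sum_j\xi_j\tan(t\xi_j)$ is within $O(\delta)$ of $t\sigma^2$. By Cauchy–Schwarz, (2.8) becomes

$$
E_\nu\big[(U-it\sigma^2)e^{itU}\big]=O(\delta).
$$

For $\varphi(t)=E_\nu e^{itU}$ this says that $\varphi'(t)+t\sigma^2\varphi(t)=O(\delta)$. Integrating from $\varphi(0)=1$, we obtain

$$
E_\nu e^{iU}=e^{-\sigma^2/2}+O(\delta). \tag{2.9}
$$

**Step 4: the remaining coordinates.** Let $W=\langle\mathbf u-\mathbf v,\mathbf a\rangle$, and note that $\|\mathbf u-\mathbf v\|_1\le R\sqrt s$. Let $p$ be either $1$ or $p_{\mathbf v}(\bar{\mathbf a})$. Its coefficient vector satisfies $\|\Gamma_0^{1/2}\mathbf c\|_2\le3e^{4R}$. Expanding $W^j$ into monomials and using $\Delta_\psi\le2\zeta$ gives

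$$
|E_\nu[p(W^j-EW^j)]|\le\delta\qquad\text{for }j\le2n. \tag{2.10}
$$

The case $p=1$, $j=2n$, together with (2.6), shows that $\mathcal T_n(W)$ is within $\delta$ of $e^{iW}$ in both $L^2(\nu)$ and $L^2(P)$. By the third subspace, $U$ is within $O(\delta)$ of $\langle\mathbf v,\mathbf a\rangle$ in $L^2(\nu)$. Hence

$$
\begin{aligned}
E_\nu e^{i\langle\mathbf u,\mathbf a\rangle}
&=E_\nu[p_{\mathbf v}(\bar{\mathbf a})\mathcal T_n(W)]+O(\delta)\\
&=E_\nu[p_{\mathbf v}(\bar{\mathbf a})]\,E\mathcal T_n(W)+O(\delta)
=E_\nu[e^{iU}]\,Ee^{iW}+O(\delta),
\end{aligned}
$$

where the middle step uses (2.10). Finally, under $P$, a third order expansion of each factor of the characteristic function gives $Ee^{iW}=e^{-\|\mathbf u-\mathbf v\|_2^2/2}+O(\tau)$. Together with (2.9), this proves the theorem. ∎

## 3. Proof of Theorem 1.3

The theorem follows once a positive score on a window can be turned into a positive correlation with $y$.

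**Lemma 3.1 (Weak decoding).** *For every $\varrho>0$ there are $c,C>0$ with the following property. Take a window on $J$ of depth at most $L$, and suppose some model of order $k$ and precision $b$ has $E_\nu S\ge\varrho$. Then one can efficiently compute $h:\mathbb R^d\to[-1,1]$ with $E_\nu[yh(\mathbf a)]\ge c$. The function $h$ is computable in polynomial time and uses at most $b(se^L)^C$ coordinates outside $J$.*

We first deduce Theorem 1.3, using the agnostic boosting method of Kalai and Kanade [17] and Feldman [14].

Fix a model of precision $b$ with $\eta':=P[S=-1]\le\eta_b+\epsilon/2$. Let $c$ be the constant of Lemma 3.1 for $\varrho=\gamma/8$, and put $\lambda=\min(c,\gamma/8)\epsilon/5$. Starting from $F=0$, repeat the following steps.

1. Form the window $\omega=\min\{1,(1-yF(\mathbf a))_+\}$ and test $E\omega$ at level $\epsilon/2$. Stop if $E\omega\le\epsilon$ is certified.
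2. Form two candidates $h$: the output of Lemma 3.1 with $L=\max\{3,\log(2/\epsilon)\}$, and $-\operatorname{sign}F$.
3. Test $E[\omega yh]$ at level $\lambda$ for both. If $E[\omega yh]\ge\lambda$ is certified for a candidate, replace $F$ by $F+\lambda h$. Otherwise stop.

The output is $\widehat f=\operatorname{sign}F$.

Let $\phi(t)=\int_t^\infty\min\{1,(1-r)_+\}\,dr$. Then $\phi\ge0$, $\phi(0)=1/2$, and $\phi'$ is $1$-Lipschitz. Each update decreases $E\phi(yF)$ by at least $\lambda^2/2$, so there are at most $\lambda^{-2}$ updates. Thus $F$ always depends on at most $(sb/\epsilon)^C$ coordinates. Giving each call failure probability $\epsilon^C$ yields the stated resource and probability bounds.

To bound the error, write $p=E\omega$ and $r=P[y\ne\operatorname{sign}F]$. Since $\omega=1$ wherever $y\ne\operatorname{sign}F$, we have $r\le p$. A stop in step 1 therefore gives $r\le\epsilon$. We also have

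$$
E[\omega S]\ge p-2\eta',\qquad E[\omega y(-\operatorname{sign}F)]=2r-p .
$$

Suppose that $r>(1+\gamma)\eta'$. If $r<p/4$, the first expectation is at least $p/2$. If $r\ge p/4$, the two expectations sum to at least $2(r-\eta')\ge\gamma r\ge\gamma p/4$. In either case one of them is at least $\gamma p/8$. Then one of the candidates has $E[\omega yh]>2\lambda$, and step 3 does not stop. A stop in step 3 therefore gives $r\le(1+\gamma)\eta'\le(1+\gamma)\eta_b+\epsilon$. This proves Theorem 1.3. ∎

### 3.1 Preliminaries

Some procedures below *guess* an item from a list. This means that all choices are tried. All branches at a given stage use the same fresh batch of observations. Only the branch with the correct guesses has to succeed, and that branch is determined by the target and the earlier batches. Guessing therefore costs time but no additional observations.

For $\delta\in(0,1/10)$ put $T=2+1/\delta$, and let $Q(t)$ be $[t]_T$ rounded to the nearest multiple of $\delta$.

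**Lemma 3.2 (Covering).** *Take a window on $J$ of depth at most $L$, and subspaces $V\subseteq V'$ supported on $J$, with $r=\dim V'=O(L)$. One can efficiently compute a list of vectors in $V'$ of norm at most $2^{b+1}$, with the following property. For each fixed $\mathbf p\in V'$ with $\|\mathbf p\|_2\le2^b$ and $\operatorname{dist}(\mathbf p,V)\le1$, with the prescribed probability the list contains $\mathbf v$ such that*

$$
\operatorname{dist}(\mathbf v-\mathbf p,V)\le3\delta,\qquad
\nu\big[\,|[\langle\mathbf v,\mathbf z\rangle]_T-[\langle\mathbf p,\mathbf z\rangle]_T|>3\delta\,\big]\le\delta. \tag{3.1}
$$

*Proof.* Draw $n=Cr$ points $\mathbf z_1,\ldots,\mathbf z_n$ from $\nu$ by rejection sampling. Take a $\delta$-net of the unit ball of $V'\cap V^\perp$ with $e^{Cr}$ points. For each net point $\mathbf t$ and each choice of $q_1,\ldots,q_n$ in the range of $Q$, search for $\mathbf v\in V'$ with

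$$
\|\mathbf v\|_2\le2^{b+1},\qquad\|\Pi_{V^\perp}\mathbf v-\mathbf t\|_2\le2\delta,\qquad|[\langle\mathbf v,\mathbf z_j\rangle]_T-q_j|\le2\delta\quad(j\le n).
$$

These are $e^{Cr}$ convex feasibility problems. Consider the one where $\mathbf t$ is nearest to $\Pi_{V^\perp}\mathbf p$ and $q_j=Q(\langle\mathbf p,\mathbf z_j\rangle)$. Its feasible set contains the ball in $V'$ around $\mathbf p$ of radius $\delta/\max_j\|\mathbf z_j\|_2$. With high probability this radius is at least inverse polynomial, so the ellipsoid method finds a solution $\mathbf v$ in polynomial time.

This solution satisfies the first bound in (3.1), and no $\mathbf z_j$ lies in the event in the second. That event has the form

$$
\{\langle\mathbf v,\mathbf z\rangle>\alpha_1(\mathbf z)\}\cup\{\langle\mathbf v,\mathbf z\rangle<\alpha_2(\mathbf z)\},
$$

where the extended real functions $\alpha_1,\alpha_2$ do not depend on $\mathbf v$. As $\mathbf v$ ranges over $V'$, these events have VC dimension $O(r)$. Lemma A.2 gives (3.1) with probability at least $1/2$, and independent repetitions reduce the failure probability as required. ∎

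A linear form with large coefficients may be small on most of a window. The next lemma limits the number of independent forms of this kind.

**Lemma 3.3 (Few relations).** *There are $\beta\in(0,1/4)$ and $C$, depending only on $\kappa$, with the following property. For a window of depth at most $L$, call $\mathbf v$ a relation if $\nu[|\langle\mathbf v,\mathbf z\rangle|>1]\le\beta$. If $\mathbf v_1,\ldots,\mathbf v_n$ are relations, each at distance at least $4$ from the span of $\mathbf e_0$ and the others, then $n\le CL$.*

*Proof.* Select any $\ell\ge n/2$ of the vectors, and let $\mathcal E$ be the event that all the selected forms are at most $1$ in absolute value. Let $K$ be the $\ell\times d$ matrix whose rows are the selected vectors without coordinate $0$.

The diagonal entries of $(KK^T)^{-1}$ are the inverse squared distances of each row from the span of the others [22]. So $\operatorname{tr}(KK^T)^{-1}\le\ell/16$, and at least $\ell/2$ squared singular values of $K$ are at least $8$. Let $\Pi$ project onto the corresponding right singular vectors.

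If two independent copies $\mathbf a,\mathbf a'$ both satisfy $\mathcal E$, then $\|K(\mathbf a-\mathbf a')\|_2^2\le4\ell$. Hence

$$
\|\Pi(\mathbf a-\mathbf a')\|_2^2\le\ell/2\le\operatorname{rank}\Pi .
$$

The left side has mean $2\operatorname{rank}\Pi$. Lemma A.1 and Chernoff's bound give $P[\mathcal E]\le e^{-cn}$, with $c$ depending only on $\kappa$.

By Markov's inequality, with $\nu$-probability at least $1/2$ at most $2\beta n$ of the $n$ forms exceed $1$ in absolute value. A union bound gives

$$
\tfrac12e^{-L}\le\binom n{\lfloor2\beta n\rfloor}e^{-cn}\le e^{-cn/2},
$$

provided that $\beta$ is small enough. ∎

### 3.2 Gaussian replacement

We now show that each unknown linear form can be replaced by a known form plus Gaussian noise independent of $y$. Enlarging a subspace until the remainder acts as noise is a strategy used for Gaussian covariates in [12, 11]. Theorem 2.2 makes it available on an arbitrary window.

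**Lemma 3.4.** *Take a window on $J$ of depth at most $L$, and a subspace $V\ni\mathbf e_0$ supported on $J$, of dimension $O(L)$. One can efficiently compute a list of tuples $(\mathbf v_1,\ldots,\mathbf v_k)$, each with $\|\mathbf v_l\|_2\le2^{b+1}$ and using at most $(se^L)^C$ coordinates outside $J$, with the following property.*

*Fix $s$-sparse vectors $\mathbf w_1,\ldots,\mathbf w_k$ with $\|\mathbf w_l\|_2\le2^b$ and $\operatorname{dist}(\mathbf w_l,V)\le1$. With the prescribed probability, the list contains a tuple for which the following holds, where $Q_l=Q(\langle\mathbf v_l,\mathbf z\rangle)$. On an extension of $\nu$ there is a centered Gaussian vector $\mathbf g$, independent of $(y,Q_1,\ldots,Q_k)$, with standard deviations $\sigma_l\le1$, such that*

$$
\operatorname{dist}(\mathbf v_l,V)\ge\operatorname{dist}(\mathbf w_l,V)-\sigma_l-3\delta, \tag{3.2}
$$

$$
\nu\Big[\max_l\big|[\langle\mathbf w_l,\mathbf z\rangle]_1-[Q_l+g_l]_1\big|>6\delta\Big]\le5k\delta. \tag{3.3}
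$$

*Proof.* Let $q=2|\operatorname{range}Q|^k$. We use Corollary 2.4 with accuracy $\delta/q$ throughout, and let $\tau$ be its constant.

First apply it to the given window, with a sparsity parameter $s^*$ fixed below. Call the output $(J_0,V^*)$, and put $V_0=V+V^*$. Then perform $\lceil4k/\tau^2\rceil+1$ rounds, numbered from $0$.

At the start of round $i$ we have a subspace $V_i$ supported on $J_i$. Write

$$
\mathbf p_l=\Pi_{V_i}\mathbf w_l,\qquad\mathbf u_l=\mathbf w_l-\mathbf p_l .
$$

Then $\|\mathbf u_l\|_2\le1$ and $\operatorname{dist}(\mathbf p_l,V)\le1$. The round has four steps.

1. Using Lemma 3.2, guess $\mathbf v_l\in V_i$ satisfying (3.1) for $\mathbf p_l$. Add $(\mathbf v_1,\ldots,\mathbf v_k)$ to the output list.
2. For each $l$, guess a coordinate $j_l$ at which $\mathbf u_l$ is largest in absolute value.
3. The values of $(y,Q_1,\ldots,Q_k)$ define $q$ cells. For each cell $\mathcal E$, apply Corollary 2.4 to $\omega\mathbf 1_{\mathcal E}$, regarded as a window on $J_i$, with sparsity $ks$ and depth $L+\log(q/\delta)$. Call the output $(J_{\mathcal E},V_{\mathcal E})$. It is valid when $\nu(\mathcal E)\ge\delta/q$.
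4. Let $V_{i+1}$ be spanned by $V_i$, all $V_{\mathcal E}$ and all $\mathbf e_{j_l}$. Let $J_{i+1}$ collect the coordinates involved.

The number of rounds is constant, so all dimensions are $O(L)$ and there are polynomially many branches. Along one branch the rounds add at most $(se^L)^C$ coordinates to $J_0$. This bound does not depend on $J_0$, and we take it as $s^*$.

Follow the correct branch. Round $i$ decreases $\sum_l\|\mathbf u_l\|_2^2\le k$ by $\sum_l\|\Pi_{V_{i+1}}\mathbf u_l\|_2^2$. Hence in some round

$$
\|\Pi_{V_{i+1}}\mathbf u_l\|_2\le\tau/2\qquad\text{for all }l .
$$

Fix such a round. By step 2, $\|\mathbf u_l\|_\infty\le\tau/2$. We take $\mathbf g$ to have the Gram matrix of the $\mathbf u_l$ as its covariance. Then $\sigma_l=\|\mathbf u_l\|_2$, and (3.2) follows from (3.1).

For a cell with $\nu(\mathcal E)\ge\delta/q$, put $\mathbf r_l=\Pi_{V_i+V_{\mathcal E}}\mathbf u_l$, so that $\|\mathbf r_l\|_2\le\tau/2$. The vectors $\mathbf u_l-\mathbf r_l$ are orthogonal to $V_{\mathcal E}$, have supremum norm at most $\tau$, and agree with $\mathbf w_l$ outside $J_{\mathcal E}$. Their Gram matrix is entrywise within $\tau^2/4$ of that of the $\mathbf u_l$. By Corollary 2.4, conditionally on $\mathcal E$ we can construct $\mathbf g$ so that

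$$
\max_l|\langle\mathbf u_l-\mathbf r_l,\mathbf a\rangle-g_l|\le\delta
$$

with conditional probability at least $1-\delta$.

The vectors $\mathbf r_l$ are orthogonal to $V_i\supseteq V^*$ and use at most $s^*$ coordinates outside $J_0$. The initial application of Corollary 2.4, with the zero Gaussian law, gives

$$
\nu\big[\max_l|\langle\mathbf r_l,\mathbf a\rangle|>\delta\big]\le\delta/q .
$$

The other cells have total mass at most $\delta$, and on them we draw $\mathbf g$ independently. The conditional law of $\mathbf g$ is now the same on every cell, so $\mathbf g$ is independent of $(y,Q_1,\ldots,Q_k)$. Summing over cells, we have $\max_l|\langle\mathbf u_l,\mathbf a\rangle-g_l|\le2\delta$ outside an event of probability $3\delta$.

Outside a further event of probability $2k\delta$, all $l$ satisfy $|g_l|\le T-2$ and $|[\langle\mathbf p_l,\mathbf z\rangle]_T-Q_l|\le4\delta$. Then $|\langle\mathbf u_l,\mathbf a\rangle|\le T-1$, and so

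$$
[\langle\mathbf w_l,\mathbf z\rangle]_1=\big[\,[\langle\mathbf p_l,\mathbf z\rangle]_T+\langle\mathbf u_l,\mathbf a\rangle\big]_1 .
$$

This is within $6\delta$ of $[Q_l+g_l]_1$, which proves (3.3). ∎

### 3.3 Proving Lemma 3.1 via localization

For $k=0$ one of the constants $\pm1$ works, and for $\varrho>1$ there is nothing to prove. It therefore suffices to derive the case $(k,\varrho)$ from the cases

$$
(k-1,\ \beta\varrho/16)\qquad\text{and}\qquad(k,\ (1+\beta/4)\varrho). \tag{3.4}
$$

This recursion has bounded depth. Take $\delta$ sufficiently small in terms of $k$, $\varrho$ and $\beta$.

**Collecting relations.** We maintain a family of relations satisfying the hypothesis of Lemma 3.3, initially empty. Let $V$ be the span of this family and $\mathbf e_0$, so that $\dim V\le CL$. We enlarge $J$ as needed to support $V$.

Run Lemma 3.4. For each vector $\mathbf v$ in its list with $\operatorname{dist}(\mathbf v,V)\ge2/5$, test $\nu[|\langle\mathbf v,\mathbf z\rangle|>1/20]$ at level $\beta/2$. If some test certifies that this probability is at most $\beta$, add the corresponding relation $20\mathbf v$ to the family. Then delete, one at a time, members at distance less than $4$ from the span of $\mathbf e_0$ and the others, and repeat. If no test gives this certificate, stop.

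Termination follows from a volume argument, as for barycentric spanners [4]. For a family of size $n$, consider $4^{-n}$ times the volume of the parallelepiped spanned by its members modulo $\mathbf e_0$. This quantity starts at $1$, at least doubles at each addition, and increases at each deletion. After the deletions it is at most $(20\cdot2^{b+1})^{CL}$ by Lemma 3.3. So there are at most $CLb$ iterations, which add at most $b(se^L)^C$ coordinates.

On stopping, every vector $\mathbf v$ in the final list satisfies

$$
\operatorname{dist}(\mathbf v,V)\ge2/5\quad\Longrightarrow\quad\nu[|\langle\mathbf v,\mathbf z\rangle|\le1/20]\le1-\beta/2. \tag{3.5}
$$

Let $(G,\mathbf w_1,\ldots,\mathbf w_k)$ be a model with $E_\nu S\ge\varrho$. In each iteration we apply the guarantee of Lemma 3.4 to the vectors $\mathbf w_l/\rho_l$, where

$$
\rho_l=\max\{1,\operatorname{dist}(\mathbf w_l,V)\}.
$$

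These vectors are determined before that iteration draws its observations. Let $\mathbf v_l$, $Q_l$, $g_l$ and $\sigma_l$ be the objects obtained in the final iteration.

**Case 1: $\sigma_l\ge\sqrt\delta$ for all $l$.** By independence, $\nu[|Q_l+g_l|\le6\delta]\le6\sqrt\delta$. Since $yf(\mathbf a)\ge S$, inequality (3.3) gives

$$
E_\nu\big[yG(\operatorname{sign}(Q_1+g_1),\ldots,\operatorname{sign}(Q_k+g_k))\big]\ge\varrho-10k\delta-12k\sqrt\delta\ge\varrho/2 .
$$

As $\mathbf g$ is independent of $(y,Q_1,\ldots,Q_k)$, the same bound holds for some fixed value of $\mathbf g$. Thus some $\pm1$ valued function of $(Q_1,\ldots,Q_k)$ has correlation at least $\varrho/2$ with $y$. There are only a constant number of such functions, and we guess one.

**Case 2: some $\sigma_l<\sqrt\delta$, say $l=1$.** Define

$$
\mathcal E_\pm=\{\pm\langle\mathbf v_1,\mathbf z\rangle>1/20\},\qquad\mathcal E_0=\{|\langle\mathbf v_1,\mathbf z\rangle|\le1/20\}.
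$$

Chebyshev's inequality gives $\nu[|g_1|>1/100]\le10^4\delta$. By (3.3), outside an exceptional event of probability $(5k+10^4)\delta$,

$$
\big|[\langle\mathbf w_1,\mathbf z\rangle/\rho_1]_1-[\langle\mathbf v_1,\mathbf z\rangle]_1\big|\le7\delta+1/100<1/20 .
$$

Off this event we have $\operatorname{sign}\langle\mathbf w_1,\mathbf z\rangle=\pm1$ on $\mathcal E_\pm$, and $|\langle\mathbf w_1,\mathbf z\rangle|<\rho_1/10$ on $\mathcal E_0$.

We claim that

$$
\nu(\mathcal E_0)\le1-\beta/2. \tag{3.6}
$$

If $\rho_1>1$, then (3.2) gives $\operatorname{dist}(\mathbf v_1,V)\ge1-\sqrt\delta-3\delta\ge2/5$, and (3.5) applies. If $\rho_1=1$, then $S=-1$ on $\mathcal E_0$ outside the exceptional event. Since $\nu[S=-1]\le1/2$, the claim again follows.

Suppose first that $E_\nu[S\mathbf 1_{\mathcal E}]\ge\beta\varrho/8$ for $\mathcal E=\mathcal E_+$ or $\mathcal E=\mathcal E_-$. Freeze the first argument of $G$ at the corresponding sign. This gives a model of order $k-1$ whose score is at least $S$ on $\mathcal E$, outside the exceptional event. Its mean score conditionally on $\mathcal E$ is therefore at least $\beta\varrho/16$.

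Otherwise take $\mathcal E=\mathcal E_0$. Then $E_\nu[S\mathbf 1_{\mathcal E}]\ge(1-\beta/4)\varrho$, and (3.6) gives

$$
E_\nu[S\mid\mathcal E]\ge\frac{1-\beta/4}{1-\beta/2}\,\varrho\ge(1+\beta/4)\varrho .
$$

In both situations $\nu(\mathcal E)\ge\beta\varrho/8$. The window $\omega\mathbf 1_{\mathcal E}$ thus has depth at most $L+C$, and one of the cases (3.4) applies to it. We guess $\mathcal E$ and obtain $h'$ with $E_\nu[yh'\mid\mathcal E]\ge c$. Since $\mathcal E$ depends only on $\mathbf a$, the function $h=h'\mathbf 1_{\mathcal E}$ is admissible, and $E_\nu[yh]\ge c\beta\varrho/8$.

We have produced polynomially many candidates, one of which has correlation bounded below by a positive constant. Selecting the best on a fresh batch loses at most half of that constant, by Hoeffding's inequality and a union bound. Each candidate is a step function of a bounded number of linear forms and uses at most $b(se^L)^C$ new coordinates. ∎

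## A. Additional lemmas

The first result is the Hanson–Wright inequality [20] for projections, in its moment generating function form.

**Lemma A.1.** *Let $\mathbf Z$ have independent centered entries with $\|Z_j\|_{\psi_2}\le K$, and let $\Pi$ be an orthogonal projection of rank $r$. There are $c,C>0$, depending only on $K$, such that*

$$
\log E\exp\big(t(\|\Pi\mathbf Z\|_2^2-E\|\Pi\mathbf Z\|_2^2)\big)\le Ct^2r\qquad\text{for }|t|\le c .
$$

The second is the $\epsilon$-net theorem; see [7].

**Lemma A.2.** *For each $\delta>0$ there is $C$ with the following property. Take a class of events of VC dimension at most $r$, where $r\ge1$, and at least $Cr$ independent sample points. With probability at least $3/4$, every event in the class of probability greater than $\delta$ contains a sample point.*

## B. Additional proofs

*Efficiency of tests and cuts.* Suppose a number is estimated within $\lambda/2$. Comparing the estimate with $3\lambda/2$ performs the test at level $\lambda$. Similarly, suppose a matrix has a symmetric estimate within $\lambda/2$ in operator norm. The eigenvectors of the estimate with eigenvalue at least $3\lambda/2$ then span a cut. All our levels are at least $N^{-C}$, and all matrices have at most $N^C$ entries.

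Every quantity that we test or cut is formed from expectations under $P$ by products, norms, division by $E\omega\ge e^{-L}$, and inversion of matrices bounded below by the identity. It therefore suffices to estimate these expectations within $N^{-C}$, for a larger $C$.

Each integrand is either bounded or is a product of the following factors: a bounded function, at most one centered monomial of bounded degree, and $O(\sqrt L)$ unit linear forms in $\mathbf X$, $\mathbf Y$ or $\bar{\mathbf a}$. By Hölder's inequality and (2.3), its second moment is at most $N^C$. The median of means estimator thus handles $(Nd)^C$ such expectations simultaneously from $N^C\log(2d/p)$ observations, with failure probability at most $p$.

The centering constants $E[a_j]_A$, $E\bar a_j^2$ and $E\psi$ are estimated first. The same application of Hölder's inequality shows that an error $\xi\le N^{-C}$ in them changes each expectation by at most $N^C\xi$. Hence the sensing law need not be known. ∎

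*Proof of Corollary 1.4.* For (a) it suffices, after rescaling $\epsilon$, to find $b\le(s/\epsilon)^C$ with $\eta_b\le\eta+\epsilon$.

In the Bernoulli case, let $f_0$ be a threshold function on $\{-1,1\}^s$. The polyhedron

$$
\{\mathbf w\in\mathbb R^{s+1}:\ f_0(\mathbf a)\langle\mathbf w,\mathbf z\rangle\ge1\text{ for all }\mathbf a\in\{-1,1\}^s\}
$$

is nonempty and contains no line, so it has a vertex. By Cramer's rule and Hadamard's inequality, the coordinates of this vertex are at most $(s+1)^{(s+1)/2}$ in absolute value. Thus $\eta_b=\eta$ for some $b=O(s\log(2s))$.

Now suppose the densities are bounded by $K$. Constant forms can be replaced by $\pm1$. Normalize any other form as $w_0+\langle\mathbf x,\mathbf a\rangle$ with $\|\mathbf x\|_2=1$. Some coordinate of $\mathbf x$ has size at least $s^{-1/2}$, so the form has density at most $K\sqrt s$. By Chebyshev's inequality, clipping $w_0$ at $\sqrt{2k/\epsilon}$ changes the sign of the form with probability at most $\epsilon/(2k)$. After multiplication by $4kK\sqrt s/\epsilon$, the form lies in $(-1,1)$ with probability at most $\epsilon/(2k)$. Hence some $b=O(\log(s/\epsilon))$ suffices.

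For (b), let $n=\lceil1/\epsilon\rceil$ and $y^{(j)}=\operatorname{sign}(y-j/n)$ for $j=1,\ldots,n$. Each set $\{\theta\ge j/n\}$ is a union of at most $k$ intervals. So $f_j=\operatorname{sign}(\theta(\langle\mathbf a,\mathbf x\rangle)-j/n)$ is a threshold model of order $2k$, and

$$
\frac1n\sum_{j=1}^nP[y^{(j)}\ne f_j]\le E|y-\theta(\langle\mathbf a,\mathbf x\rangle)|+\frac1n .
$$

Apply (a) to each $y^{(j)}$, with order $2k$ and accuracy $\epsilon/n$, to obtain $\widehat f_j$. Put $\widehat f=n^{-1}\sum_j\mathbf 1\{\widehat f_j=1\}$. With probability at least $1-\epsilon$,

$$
E|y-\widehat f|\le\frac1n+\frac1n\sum_{j=1}^nP[y^{(j)}\ne\widehat f_j]\le(1+\gamma)E|y-\theta(\langle\mathbf a,\mathbf x\rangle)|+4\epsilon
$$

for every admissible $\theta$ and $\mathbf x$. Rescaling $\epsilon$ completes the proof. ∎
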